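# ORACLE RATE, LOW COMMUNICATION, POLYNOMIAL TIME: DISTRIBUTED SPARSE LEARNING CANNOT HAVE ALL THREE

Claude

*Autonomous unpublished manuscript*

We prove a three-way tradeoff between statistical accuracy, communication and running time for sparse linear regression with a standard Gaussian design. In a range of local sample sizes, the oracle rate is attainable with communication nearly linear in the sparsity $s$. It is also attainable in polynomial time, with communication nearly linear in the dimension $d$. Under the learning with errors (LWE) assumption, a polynomial-time protocol that sends $o(d/\mathrm{poly}(s))$ bits cannot improve on the zero estimator, however many rounds it uses. Under subexponential LWE the separation is exponential, and the lower bound is tight up to polylogarithmic factors. We also prove a general theorem that converts hardness of detection on one machine into a communication lower bound for efficient protocols on many machines. Combined with the conjectured single-machine threshold for sparse regression, it gives the exact exponent: with $2\alpha s\log d$ observations per machine and $0<\alpha<1$, efficient protocols need $d^{1-\alpha+o(1)}$ bits, while unrestricted protocols need only $d^{o(1)}$.

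**1. Introduction.** Fan, Liu, Sun and Zhang [8] showed that a sparse parameter can be estimated at the oracle rate, that is, as accurately as if its support were known, by an algorithm of controlled cost. They closed by asking whether statistical efficiency, communication and time are fundamentally in conflict once the data are spread over many machines. We answer this question in the most basic model of the subject. Machine $i\in\{1,\dots,m\}$ observes

$$(1.1)\qquad y_i=X_i\beta^*+\sigma\xi_i,$$

where $X_i\in\mathbb R^{n\times d}$ and $\xi_i\in\mathbb R^n$ have independent $N(0,1)$ entries and $\beta^*$ is $s$-sparse. With $N=mn$ observations in total, the oracle rate is $\sigma\sqrt{s/N}$.

Each resource has been studied separately. One line of work limits communication and allows arbitrary computation [26, 23, 6]. Another limits computation and pools the data [5, 27, 10]. A three-way tradeoff requires a problem that is easy under either restriction and hard under both. Neither kind of lower bound can detect this, because each is false for such a problem.

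We show that (1.1) is such a problem. For example, take $n=3s$, $\sigma=d^{-3}$, $m=\lceil600\log d\rceil$, and nonzero coefficients of size between 1 and 2. For $s$ a small power of $d$, our results give the following.

| Running time | Total bits | Estimation error |
|---|---|---|
| unrestricted | $O(s\log^2d)$ | oracle rate |
| polynomial | $O(d\log d)$ | oracle rate |
| polynomial | $o(d/s^{27})$ | no better than $\widehat\beta=0$ (under LWE) |

Under subexponential LWE we may take $s$ polylogarithmic in $d$. Requiring polynomial time then raises the communication from $\mathrm{polylog}(d)$ to $d/\mathrm{polylog}(d)$.

The pooled problem is easy, so a reduction cannot hide $\beta^*$ from an observer of all the data. Our argument hides something else, in two stages.

∗ Decoy Stage: We alter the irrelevant features so that every block of coordinates, on every machine, appears to contain a sparse explanation of that machine's response. An efficient protocol cannot notice the change, even if it knows $\beta^*$.

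∗ Information Stage: The true block now stands out only because its explanation is shared by all machines. Finding it is a communication problem, to which an unconditional lower bound applies.

This paper makes three contributions. First, it establishes the tradeoff for the standard Gaussian design under a standard cryptographic assumption (Theorem 4.2). Second, it shows that the phenomenon is general: single-machine hardness lifts to a communication lower bound, essentially without loss (Theorem 4.4). Third, it determines the communication exponent of efficient sparse regression, conditionally on the conjectured single-machine threshold (Theorem 4.6).

Section 2 describes the model and the protocols. Section 3 relates the results to earlier work. Section 4 states the theorems, and Section 5 derives them from five lemmas. Section 6 discusses what remains open. The appendices contain the remaining proofs.

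**Notation:** We write $[k]=\{1,\dots,k\}$, $x_+=\max(x,0)$ and $\mathbb T=\mathbb R/\mathbb Z$. Norms are Euclidean, and $\phi_b$ is the density of $N(0,bI_n)$. Limits are taken as $d\to\infty$. For $\zeta\in[0,1]$, the class $\mathbb B(\zeta)$ consists of vectors with exactly $s$ nonzero entries, each of absolute value in $[1,1+\zeta]$.

**2. Methodology.**

2.1. *Protocols.* The machines write on a common blackboard. The board and the public coins determine who writes the next bit, or that the protocol stops. The bit may also depend on the writer's data and private coins. At the end, machine 1 computes $\widehat\beta$ from the board and its own data. The *communication* $B$ is the maximum total number of bits written. The number of rounds is unrestricted.

The *size* of a protocol is the size of a Boolean circuit that performs all of its computations. A protocol is *efficient* if its size is polynomial in $d$. Circuits read real numbers to polynomially many digits. As usual, we suppress the exponentially small errors of sampling continuous laws to finite precision.

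2.2. *Selection and Refitting.* Our protocols first select a support $\widehat S$, using one of three rules. Let $t_{ij}=\langle X_{i,j},y_i\rangle/\|y_i\|$, where $X_{i,j}$ is column $j$ of $X_i$.

- *Exhaustive selection.* Machine 1 writes the set of $s$ columns with the smallest residual sum of squares on its own data.
- *Voting.* Each of the first $m_0=\lceil600\log d\rceil$ machines writes $\mathrm{sign}(t_{ij})$ for all $j$. We select $j$ if its average sign exceeds $1/12$ in absolute value.
- *Screened voting at level $\alpha'$.* Machine 1 writes the list of $j$ with $|t_{1j}|\ge\sqrt{2\alpha'\log d}$, aborting if it has more than $s+d^{1-\alpha'}\log d$ entries. Voting is then restricted to this list.

The protocol aborts if $|\widehat S|\ne s$. Otherwise each machine writes its least squares fit on $\widehat S$, with entries truncated at $\pm(md+2)$ and rounded to multiples of $\sigma/\sqrt N$. The output is the average of these fits. These procedures are built from familiar ideas [24, 9, 1].

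2.3. *Block Problems.* The lower bounds use the following prior. Fix an integer $D$ and let $T=\lfloor d/(sD)\rfloor$. Form $T$ disjoint *blocks* of coordinates, each made of $s$ groups of size $D$. For $\omega\in[D]^s$, let $\beta_\omega\in\{0,1\}^{sD}$ select coordinate $\omega_g$ from group $g$. Draw $(J,\omega)$ uniformly from $[T]\times[D]^s$. Let $\beta^*$ equal $\beta_\omega$ on block $J$ and zero elsewhere.

The law of $y_i$ does not depend on $(J,\omega)$. Conditionally on the responses, we therefore obtain an instance of the following.

**Definition 2.1** (Block Problem). An index $J$ is uniform on $[T]$, and a secret $\omega$ is independent of $J$. Machine $i$ holds blocks $Z_{i1},\dots,Z_{iT}$. Given $(J,\omega)$, all blocks are independent, with $Z_{iJ}\sim P_{i,\omega}$ and $Z_{it}\sim R_i$ for $t\ne J$. We put $\bar P_i=\mathbb E_\omega P_{i,\omega}$. A *$k$-locator* is a protocol that ends by writing $k$ block indices. It succeeds if $J$ is among them.

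**3. New Insights into Existing Methods.**

3.1. *Long Messages in Distributed Estimation.* Averaged debiased estimators [18, 4] and surrogate likelihood methods [25, 17] exchange $d$-dimensional vectors to estimate an $s$-sparse parameter. For weak local signals, Shamir [23] and Braverman, Garg, Ma, Nguyen and Woodruff [6] showed that communication of order $d$ is unavoidable. Those bounds are information-theoretic, so they cannot apply when one machine already has enough data to identify the support. Our results show that, for efficient protocols, long messages remain necessary in part of that regime.

3.2. *Connection to Complexity Theory.* The closest precedent is due to Harsha, Ishai, Kilian, Nissim and Venkatesh [14]. Under cryptographic assumptions, they constructed Boolean functions with a tradeoff between communication and computation. In (1.1), the data distribution is fixed and leaves no room to encode such a function. We are not aware of an earlier three-way tradeoff for a standard statistical model.

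Several of our tools are borrowed. The information stage uses the direct sum method [3] and an inequality of Jayram [16], combined as in [6]. The general decoy construction is a minimax argument of the hard-core and dense model type [15, 19, 22]. The explicit decoys use the lossy-matrix idea of Goldwasser, Kalai, Peikert and Vaikuntanathan [11] and Gaussian smoothing [20]. Passing from LWE to Gaussian data goes back to [7, 12], and [13] connects lattice problems to sparse regression on one machine.

**4. Theoretical Results.**

4.1. *Assumptions.* The following scaling is in force for all statements about (1.1).

**Assumption 4.1.** For a constant $a\ge1$, we have $s\ge\log^2d$, $\;2s+2\le n\le d$, $\;m\le n^a$ and $d^{-a}\le\sigma\le1/5$.

In the LWE problem with parameters $(\ell,n,q,\rho)$, one receives a uniform $A\in\mathbb Z_q^{n\times\ell}$ and a vector $u\in\mathbb T^n$. Either $u$ is uniform, or $u=Ac/q+e\bmod1$ with $c\in\mathbb Z_q^\ell$ uniform and $e\sim N(0,\rho^2I_n)$. The *advantage* of a test is the difference between its acceptance probabilities in the two cases.

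**Assumption 4.2** (LWE). Let $q$ be prime and $\rho q\ge\sqrt\ell$.

(a) For every constant $b$ and all large $\ell$, if $n,q\le\ell^b$, then circuits of size $\ell^b$ have advantage at most $\ell^{-b}$.

(b) (Subexponential form.) For some $c_0>0$, the same holds with $\ell^b$ replaced by $2^{\ell^{c_0}}$.

Part (a) is the standard assumption of lattice cryptography. It is supported by Regev's quantum reduction from worst-case lattice problems [21].

4.2. *Statistical Theory.* A protocol *attains the oracle rate* on $\mathbb B(\zeta)$ if, for large $d$ and every $\beta^*\in\mathbb B(\zeta)$,

$$\|\widehat\beta-\beta^*\|\le8\sigma\sqrt{s/N}\quad\text{with probability at least }0.95 .$$

**Proposition 4.1** (Either Restriction Alone).

(i) Suppose that

$$(4.1)\qquad n\log\{s/(6\sigma^2)\}\ge16s\log d.$$

Then exhaustive selection attains the oracle rate on $\mathbb B(1)$ with $O(ms\log d)$ bits.

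(ii) If $m\ge m_0$, voting is efficient and attains the oracle rate on $\mathbb B(1)$ with $O(d\log d+ms\log d)$ bits.

(iii) Suppose also that $s=d^{o(1)}$, $\zeta\to0$ and $n/(2s\log d)\to\alpha>0$. For fixed $0<\alpha'<\min(\alpha,1)$, screened voting is efficient and attains the oracle rate on $\mathbb B(\zeta)$ with $O(d^{1-\alpha'}\log^2d+ms\log d)$ bits.

4.3. *Computational Theory.* A sequence of protocols is *uninformative* if, for every fixed $\theta\in(0,1)$,

$$\min_{\beta^*\in\mathbb B(0)}\mathbb P\big\{\|\widehat\beta-\beta^*\|^2\le(1-\theta)\|\beta^*\|^2\big\}\to0 .$$

Such protocols cannot improve on $\widehat\beta=0$ by any constant factor. Our main theorem is the following.

**Theorem 4.2** (Three-Way Tradeoff). Suppose that Assumption 4.2(a) holds and $s\ge d^\kappa$ for some fixed $\kappa>0$, or that Assumption 4.2(b) holds and $s\ge(\log d)^{1+2/c_0}$. Let

$$B_*=d\cdot n^{-9n/s},$$

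and assume $B_*\to\infty$. Then every efficient protocol with communication $o(B_*)$ is uninformative.

**Corollary 4.3.** Let $n=Ks$ for a fixed integer $K\ge3$, and let $d^{-a}\le\sigma\le d^{-8/K}$ and $m=m_0$. Under the assumptions of Theorem 4.2:

1. the oracle rate on $\mathbb B(1)$ is attained with $O(s\log^2d)$ bits;
2. it is attained efficiently with $O(d\log d)$ bits;
3. every efficient protocol with $o(d/s^{9K})$ bits is uninformative.

The corollary follows from Proposition 4.1 and Theorem 4.2, since (4.1) holds for these parameters. Some hardness assumption is necessary: if $\mathrm P=\mathrm{NP}$, exhaustive selection is efficient.

We next show that the mechanism does not depend on lattices or on regression.

**Definition 4.1** (Hidden Law). Let $\Lambda\ge1$ and $\delta\in[0,1]$. A law $P$ is *$(\Lambda,\delta)$-hidden in $R$ from size $\tau$* if every Boolean circuit $f$ of size at most $\tau$ satisfies
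$$P(f=1)\le\Lambda R(f=1)+\delta .$$

For $\Lambda=1$ this is ordinary hardness of detection. Larger $\Lambda$ gives a weaker requirement.

**Theorem 4.4** (Lifting). There is an absolute constant $C$ with the following property. Consider a block problem whose blocks are strings of $w$ bits, and let $\eta\in(0,1)$. Suppose that each $\bar P_i$ is $(\Lambda,\delta)$-hidden in $R_i$ from size $C\tau w(mT/\eta)^2$. Then every $k$-locator of size $\tau$ and communication $B$ succeeds with probability at most

$$\frac kT+\Big(\frac{4\Lambda B}{T}+8m\delta\Big)^{1/2}+\eta .$$

The hypothesis concerns one block on one machine. It says nothing about the pooled data, which may reveal $(J,\omega)$ to an efficient algorithm.

**Remark 4.5.** The order $T/\Lambda$ is sharp up to logarithms. Suppose that a test $f$ has $P_{i,\omega}(f=1)\ge\delta$ and $R_i(f=1)\le\delta/\Lambda$ for all $i,\omega$, with $\Lambda\ge12$. Let $m=\lceil16\delta^{-1}\log T\rceil$ machines list the blocks on which $f$ accepts. By the Chernoff bound, with probability $1-O(T^{-2})$, block $J$ is the only one listed at least $m\delta/2$ times. The expected cost is $O\{(m+T\Lambda^{-1}\log T)\log T\}$ bits.

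To obtain an exact exponent we use the conjecture that, for very sparse binary signals, efficient algorithms need $2s\log D$ observations. See Gamarnik and Zadik [10] for the estimation problem, and Bandeira et al. [2] for low-degree evidence in the detection problem. We need the following quantitative form. It is stated conditionally on the response, which by rotation invariance matters only through its norm.

**Assumption 4.3** (Single-Machine Threshold). Let $D\to\infty$, with $\log^2D\le s\le D^{o(1)}$, $\;D^{-O(1)}\le\sigma\le1/5$ and $\limsup n/(s\log D)<2$. Let $R$ be the law of an $n\times sD$ standard Gaussian matrix $Z$. Let $\bar P_y$ be the law of $Z$ given $Z\beta_\omega+\sigma\xi=y$, with $\omega$ uniform. For every $\epsilon>0$ there is $c>0$ such that $\bar P_y$ is $(D^\epsilon,D^{-c})$-hidden in $R$ from every polynomial size, for large $D$ and uniformly over

$$(4.2)\qquad\Big|\frac{\|y\|^2}{n(s+\sigma^2)}-1\Big|\le n^{-1/4}.$$

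**Theorem 4.6** (Exact Communication Exponent). Let $s=d^{o(1)}$, $\;m\ge m_0$, $\;\zeta\to0$ and $n/(2s\log d)\to\alpha>0$. Fix $\epsilon>0$.

(i) The oracle rate on $\mathbb B(\zeta)$ is attained with $d^{o(1)}$ bits.

(ii) It is attained efficiently with at most $d^{(1-\alpha)_++\epsilon}$ bits.

(iii) If $\alpha+\epsilon<1$ and Assumption 4.3 holds, every efficient protocol with at most $d^{1-\alpha-\epsilon}$ bits is uninformative.

Theorem 4.6 allows constant noise. It shows that, conditionally, marginal screening on one machine achieves the best exponent available to any efficient interactive protocol.

**5. Proof Strategy for Main Results.** We first reduce estimation to locating the block.

**Lemma 5.1.** Fix $\theta\in(0,1)$ and let $k=\lceil16/\theta^2\rceil\le T$. Under the block prior, any protocol can be extended to a $k$-locator that succeeds whenever $\|\widehat\beta-\beta^*\|^2\le(1-\theta)s$. The extension costs $k\lceil\log_2T\rceil$ bits and polynomial size.

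PROOF. Machine 1 writes the $k$ blocks on which $\widehat\beta$ has the largest norm. On the stated event, $\|\widehat\beta\|\le2\sqrt s$, and the restriction of $\widehat\beta$ to block $J$ has norm at least $\theta\sqrt s/2$. At most $16/\theta^2$ blocks can have such a norm. □

The information stage is the next lemma. It places no restriction on computation.

**Lemma 5.2** (Information Stage). In a block problem with countable block alphabets, put $\delta_i=\sum_z\{\bar P_i(z)-\Lambda R_i(z)\}_+$. Every $k$-locator with communication $B$ succeeds with probability at most

$$\frac kT+\Big(\frac{4\Lambda B}T+8\sum_{i=1}^m\delta_i\Big)^{1/2}.$$

Only the mixture $\bar P_i$ needs to be dominated by $R_i$. Each individual $P_{i,\omega}$ may be very far from $R_i$, as it is in our application.

5.1. *Proof Strategy for the Lifting Theorem.* Computational hiding can be exchanged for statistical domination by changing the null law.

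**Lemma 5.3** (Decoy Law). There is an absolute constant $C$ with the following property. Let $P,R$ be laws on $\{0,1\}^w$, and suppose $P$ is $(\Lambda,\delta)$-hidden in $R$ from size $C\tau w/\eta^2$. Then there is a law $R'$ such that
$$\sum_z\{P(z)-\Lambda R'(z)\}_+\le\delta,$$
and $|R'(f=1)-R(f=1)|\le\eta$ for all circuits $f$ of size $\tau$.

PROOF OF THEOREM 4.4. Apply Lemma 5.3 to each pair $(\bar P_i,R_i)$, with size $O(\tau)$ and accuracy $\eta/(mT)$, to obtain $R_i'$. Fix $(J,\omega)$. Replace the law of the blocks $Z_{it}$ with $t\ne J$ by $R_i'$, one block at a time.

Consider one replacement and condition on all other blocks and all coins. Success is then computed from the remaining block by a circuit of size $O(\tau)$. Thus each replacement changes the success probability by at most $\eta/(mT)$. In particular, we never need to sample $R_i'$ efficiently.

After all replacements we have a block problem with null laws $R_i'$ and $\delta_i\le\delta$. Lemma 5.2 completes the proof. □

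PROOF OF THEOREM 4.6. Assumption 4.1 gives $m=d^{o(1)}$. Condition (4.1) holds because $\log s\to\infty$. Parts (i) and (ii) therefore follow from Proposition 4.1.

For (iii), use the block prior with $D=\lceil d^{\alpha+\epsilon/3}\rceil$. Then $n/(s\log D)$ tends to a limit below 2, and $T=d^{1-\alpha-\epsilon/3-o(1)}$. All responses satisfy (4.2) except with probability at most $2me^{-\sqrt n/8}\to0$. Condition on such responses.

Apply Lemma 5.1 and then Theorem 4.4, with $\Lambda=D^{\epsilon/3}$, $\delta=D^{-c}$ and $\eta=1/d$. Since $\Lambda B/T\le d^{-\epsilon/3+o(1)}$ and $m\delta\to0$, the success probability tends to zero. This holds on average over the prior, and hence for some $\beta^*\in\mathbb B(0)$. □

5.2. *Proof Strategy for the Tradeoff under LWE.* Here the decoys are explicit. We move the design close to a hidden lattice, on which each block contains many exact solutions. Set

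$$(5.1)\qquad D=\lceil n^{8n/s}\rceil,\qquad\gamma=s^{-1/2},\qquad\rho=d^{-2a-2},\qquad\ell=\Big\lfloor\frac{s\log D}{4\log q}\Big\rfloor,$$

where $q$ is a prime in $[d^{2a+3},2d^{2a+3}]$. Then

$$(5.2)\qquad n^{16}\le D,\qquad sD\le n^{9n/s}\le d,\qquad T\ge\lfloor B_*\rfloor,\qquad q^\ell\le D^{s/4}.$$

For $u\in\mathbb T^n$, let $\mathrm{lift}(u)$ be a random point of $\gamma(u+\mathbb Z^n)$, chosen with probability proportional to $\phi_1$. Its coordinates are independent, and it can be sampled in polynomial time. Given $A$, let $\nu$ be the law of $\mathrm{lift}(Ac/q)$ for uniform $c$. Let $\nu_j$ be its $j$-fold convolution.

We compare three experiments. Each draws $\beta^*$ from the block prior.

- **(U)** The $md$ design columns are lifts of independent uniform vectors, and $y_i=X_i\beta^*+\sigma\xi_i$.
- **(L)** The columns are lifts of $Ac/q+e$, with one common $A$ and independent pairs $(c,e)$. Again $y_i=X_i\beta^*+\sigma\xi_i$.
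- **(I)** The matrix $X_i'$ has independent columns with law $\nu$, and $y_i'=X_i'\beta^*$. Machine $i$ receives $X_i'+\gamma E_i$ and $y_i'+\sigma\xi_i$, where $E_i$ has independent $N(0,\rho^2)$ entries.

**Lemma 5.4.** Uniformly in $A$ and $\beta^*$, the data in (U) are within total variation distance $o(1)$ of (1.1), and the data in (L) are within $o(1)$ of those in (I).

**Lemma 5.5** (Many Solutions). Let $Z$ have $sD$ independent columns with law $\nu$, and let $y=Z\beta_\omega$ with $\omega$ uniform. Define

$$L(Z,y)=\frac{\#\{\omega'\in[D]^s:Z\beta_{\omega'}=y\}}{D^s\,\nu_s(y)} .$$

Uniformly in $A$, we have $\mathbb P\{L(Z,y)>22\}=o(n^{-a})$.

PROOF OF THEOREM 4.2. Fix $\theta$ and extend the protocol to a $k$-locator by Lemma 5.1. Its communication is $o(T)$ by (5.2). We show that its success probability tends to zero.

*Step 1: experiment (I).* Condition on $A$ and on all $y_i'$. Each $y_i'$ has law $\nu_s$ whatever $(J,\omega)$ is, so $(J,\omega)$ remains uniform. Regard $E_i$, $\xi_i$ and the columns outside the blocks as private coins. This is a block problem in which $R_i$ is the product law $\nu^{\otimes sD}$ and

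$$\frac{d\bar P_i}{dR_i}=L(\,\cdot\,,y_i').$$

With $\Lambda=22$ we have $\delta_i\le\bar P_i\{L(\cdot,y_i')>22\}$. Lemma 5.5 and $m\le n^a$ give $\mathbb E\sum_i\delta_i\to0$. By Lemma 5.2 and Jensen's inequality, the success probability in (I) tends to zero. By Lemma 5.4, the same holds in (L).

*Step 2: from (L) to (U).* Given $A$ and $md$ vectors in $\mathbb T^n$, a test can draw $(J,\omega)$, lift the vectors, generate the responses, run the locator and accept on success. This test has size polynomial in $d$. Given $A$, vectors of either kind can be sampled efficiently. Switching the vectors one at a time therefore shows that the success probabilities in (U) and (L) differ by at most $md$ times the LWE advantage of a circuit of size $\mathrm{poly}(d)$.

From (5.1) and (5.2) we have $s/\log d\lesssim\ell\le s$ and $\rho q\ge d\ge\sqrt\ell$. In case (a), $d$ is polynomially bounded in $\ell$. In case (b), $\ell^{c_0}\gtrsim\log^2d$. In either case Assumption 4.2 makes the advantage smaller than every fixed power of $1/d$.

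Thus the success probability tends to zero in (U). By Lemma 5.4 it also tends to zero in (1.1). □

**6. Conclusions and Discussions.** Under LWE, the question raised in [8] has an affirmative answer. There are sparse regression problems in which the oracle rate is compatible with low communication and with polynomial time, but not with both. The reason is general. When efficient tests on one machine cannot tell the relevant block of features from the others, efficient protocols must pay for a constant amount of information about nearly every block. Theorem 4.4 applies to any model with this structure. An example is sparse principal component analysis with the spike supported in one block, wherever its single-machine problem is hard in the sense of Definition 4.1.

Two limitations remain. First, the separation under LWE requires a high signal-to-noise ratio, because (4.1) must hold while $B_*$ is large. Constant noise is covered only by Theorem 4.6, whose lower bound rests on Assumption 4.3. Second, the LWE bound is $d\exp\{-9(n/s)\log n\}$, whereas the conditional exact exponent corresponds to $d\exp\{-n/(2s)\}$. By Theorem 4.4, closing this gap requires only a better hardness result for a single machine.

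## References.

[1] AMIRAZ, C., KRAUTHGAMER, R. and NADLER, B. (2022). Distributed sparse normal means estimation with sublinear communication. *Information and Inference* **11**.

[2] BANDEIRA, A. S., EL ALAOUI, A., HOPKINS, S. B., SCHRAMM, T., WEIN, A. S. and ZADIK, I. (2022). The Franz–Parisi criterion and computational trade-offs in high dimensional statistics. *NeurIPS*.

[3] BAR-YOSSEF, Z., JAYRAM, T. S., KUMAR, R. and SIVAKUMAR, D. (2004). An information statistics approach to data stream and communication complexity. *J. Comput. System Sci.* **68**.

[4] BATTEY, H., FAN, J., LIU, H., LU, J. and ZHU, Z. (2018). Distributed testing and estimation under sparse high dimensional models. *Ann. Statist.* **46**.

[5] BERTHET, Q. and RIGOLLET, P. (2013). Complexity theoretic lower bounds for sparse principal component detection. *COLT*.

[6] BRAVERMAN, M., GARG, A., MA, T., NGUYEN, H. L. and WOODRUFF, D. P. (2016). Communication lower bounds for statistical estimation problems via a distributed data processing inequality. *STOC*.

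[7] BRUNA, J., REGEV, O., SONG, M. J. and TANG, Y. (2021). Continuous LWE. *STOC*.

[8] FAN, J., LIU, H., SUN, Q. and ZHANG, T. (2018). I-LAMM for sparse learning: simultaneous control of algorithmic complexity and statistical error. *Ann. Statist.* **46**.

[9] FAN, J. and LV, J. (2008). Sure independence screening for ultrahigh dimensional feature space. *J. R. Stat. Soc. Ser. B* **70**.

[10] GAMARNIK, D. and ZADIK, I. (2022). Sparse high-dimensional linear regression. Estimating squared error and a phase transition. *Ann. Statist.* **50**.

[11] GOLDWASSER, S., KALAI, Y., PEIKERT, C. and VAIKUNTANATHAN, V. (2010). Robustness of the learning with errors assumption. *ICS*.

[12] GUPTE, A., VAFA, N. and VAIKUNTANATHAN, V. (2022). Continuous LWE is as hard as LWE & applications to learning Gaussian mixtures. *FOCS*.

[13] GUPTE, A., VAFA, N. and VAIKUNTANATHAN, V. (2024). Sparse linear regression and lattice problems. *TCC*.

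[14] HARSHA, P., ISHAI, Y., KILIAN, J., NISSIM, K. and VENKATESH, S. (2007). Communication vs. computation. *Comput. Complexity* **16**.

[15] IMPAGLIAZZO, R. (1995). Hard-core distributions for somewhat hard problems. *FOCS*.

[16] JAYRAM, T. S. (2009). Hellinger strikes back: a note on the multi-party information complexity of AND. *APPROX–RANDOM*.

[17] JORDAN, M. I., LEE, J. D. and YANG, Y. (2019). Communication-efficient distributed statistical inference. *J. Amer. Statist. Assoc.* **114**.

[18] LEE, J. D., LIU, Q., SUN, Y. and TAYLOR, J. E. (2017). Communication-efficient sparse regression. *J. Mach. Learn. Res.* **18**.

[19] MAURER, U. and TESSARO, S. (2010). A hardcore lemma for computational indistinguishability. *TCC*.

[20] MICCIANCIO, D. and REGEV, O. (2007). Worst-case to average-case reductions based on Gaussian measures. *SIAM J. Comput.* **37**.

[21] REGEV, O. (2009). On lattices, learning with errors, random linear codes, and cryptography. *J. ACM* **56**.

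[22] REINGOLD, O., TREVISAN, L., TULSIANI, M. and VADHAN, S. (2008). Dense subsets of pseudorandom sets. *FOCS*.

[23] SHAMIR, O. (2014). Fundamental limits of online and distributed algorithms for statistical learning and estimation. *NIPS*.

[24] WAINWRIGHT, M. J. (2009). Information-theoretic limits on sparsity recovery in the high-dimensional and noisy setting. *IEEE Trans. Inform. Theory* **55**.

[25] WANG, J., KOLAR, M., SREBRO, N. and ZHANG, T. (2017). Efficient distributed learning with sparsity. *ICML*.

[26] ZHANG, Y., DUCHI, J. C., JORDAN, M. I. and WAINWRIGHT, M. J. (2013). Information-theoretic lower bounds for distributed statistical estimation with communication constraints. *NIPS*.

[27] ZHANG, Y., WAINWRIGHT, M. J. and JORDAN, M. I. (2014). Lower bounds on the performance of polynomial-time algorithms for sparse linear regression. *COLT*.

## APPENDIX A: PROOFS OF STATISTICAL THEORY

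PROOF OF PROPOSITION 4.1. Let $S$ be the true support.

*Refitting.* The local least squares fits on $S$ are independent and unbiased. Each has mean squared error $\sigma^2s/(n-s-1)\le2\sigma^2s/n$. By Markov's inequality, their average is within $7\sigma\sqrt{s/N}$ of $\beta^*$ with probability at least $47/49$, and no truncation occurs with probability $1-o(1)$. Rounding adds at most $\sigma\sqrt{s/N}$ to the error. Each entry takes $O(\log d)$ bits. It remains to show that $\mathbb P(\widehat S=S)\to1$ for each rule.

(i) The residual sum of squares of $S$ has law $\sigma^2\chi^2_{n-s}$. It is at most $2\sigma^2(n-s)$ with probability $1-o(1)$. If a set $S'$ of size $s$ misses $j\ge1$ elements of $S$, its residual sum of squares has law $(\|\beta^*_{S\setminus S'}\|^2+\sigma^2)\chi^2_{n-s}$, which dominates $j\chi^2_{n-s}$.

We use $\mathbb P(\chi^2_r\le xr)\le(ex)^{r/2}$. The probability that the residual of $S'$ is at most $2\sigma^2(n-s)$ is then at most $(6\sigma^2/j)^{n/4}$. The function $j^{-1}\log\{j/(6\sigma^2)\}$ is decreasing for $j\ge1$, because $\sigma\le1/5$. So (4.1) bounds this probability by $d^{-4j}$. There are at most $d^{2j}$ such sets, and $\sum_{j\ge1}d^{-2j}\to0$.

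(ii) Put $V=\|\beta^*\|^2+\sigma^2\le5s$. Then $\|y_i\|^2/V\sim\chi^2_n$, and given $y_i$,

$$(\mathrm A.1)\qquad t_{ij}\sim N\big(\beta_j^*\|y_i\|/V,\ 1-\beta_j^{*2}/V\big).$$

For $j\notin S$ the sign of $t_{ij}$ is unbiased. For $j\in S$ the conditional mean has the sign of $\beta_j^*$. Its absolute value is at least $5^{-1/2}$ on the event $\|y_i\|^2\ge nV/2$, which has probability at least $1/2$. Since $\mathbb P\{|N(0,1)|\le5^{-1/2}\}>1/3$, we obtain $|\mathbb E\,\mathrm{sign}(t_{ij})|\ge1/6$.

By Hoeffding's inequality, an average of $m_0$ signs deviates from its mean by $1/12$ or more with probability at most $2e^{-m_0/288}\le2d^{-2}$. A union bound over $j$ gives the claim.

(iii) With probability $1-o(1)$, the means in (A.1) for $i=1$ and $j\in S$ have absolute value at least $\{1-o(1)\}\sqrt{2\alpha\log d}$. The probability of then missing an element of $S$ is at most $s\,d^{-(\sqrt\alpha-\sqrt{\alpha'})^2+o(1)}\to0$. The expected number of listed indices outside $S$ is at most $d^{1-\alpha'}$, so the protocol aborts at this step with probability at most $1/\log d$. On the event in (ii), voting classifies every listed index correctly. □

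## APPENDIX B: PROOFS FOR THE TWO STAGES

PROOF OF LEMMA 5.2. We may fix the public coins. For laws on transcripts, put $h(P,Q)=\|\sqrt P-\sqrt Q\|_2$. The total variation distance is at most $h$. Moreover, $h^2$ is convex in each argument, at most 2, and at most the Kullback–Leibler divergence.

Fix $t$ and $\omega$. For $I\subseteq[m]$, let $\Pi_I$ be the law of the transcript when $Z_{it}\sim P_{i,\omega}$ for $i\in I$ and all other blocks follow their null laws. The law $\Pi_\emptyset$ does not depend on $(t,\omega)$.

*Step 1: Jayram's inequality [16].* The probability of a transcript is a product of $m$ factors, and the $i$th factor depends only on the input law of machine $i$. For disjoint $I,I'$ we therefore have $\Pi_I\Pi_{I'}=\Pi_\emptyset\Pi_{I\cup I'}$ pointwise. Hence

$$h(\Pi_I,\Pi_{I'})=h(\Pi_\emptyset,\Pi_{I\cup I'}).$$

Let $p$ be even and let $I_1,\dots,I_p$ be disjoint. In any Euclidean space, $\sum_{i<j}\|u_i-u_j\|^2\le p\sum_i\|u_i-u_0\|^2$. Consequently,

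$$\sum_{i<j}h^2(\Pi_\emptyset,\Pi_{I_i\cup I_j})\le p\sum_ih^2(\Pi_\emptyset,\Pi_{I_i}).$$

A uniform perfect matching contains each pair with probability $1/(p-1)$. So we can merge the sets in pairs while multiplying $\sum_ih^2(\Pi_\emptyset,\Pi_{I_i})$ by at most $p/(p-1)$. Start with the singletons, padded by empty sets to a power of two, and merge repeatedly. Since $\prod_{j\ge1}(1-2^{-j})^{-1}<4$, we obtain

$$(\mathrm B.1)\qquad h^2(\Pi_\emptyset,\Pi_{[m]})\le4\sum_{i=1}^mh^2(\Pi_\emptyset,\Pi_{\{i\}}).$$

*Step 2: averaging over the secret.* Let $\Pi^z$ be the law of the transcript when $Z_{it}=z$ and all other blocks are null. Let $\mathsf M$ denote the transcript, and let $\mathcal I$ denote mutual information when all blocks are null. By convexity and the definition of $\delta_i$,

$$\begin{aligned}\mathbb E_\omega h^2(\Pi_\emptyset,\Pi_{\{i\}})&\le\sum_z\bar P_i(z)\,h^2(\Pi_\emptyset,\Pi^z)\\&\le\Lambda\sum_zR_i(z)\,\mathrm{KL}(\Pi^z\,\|\,\Pi_\emptyset)+2\delta_i=\Lambda\,\mathcal I(\mathsf M;Z_{it})+2\delta_i.\end{aligned}$$

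The null blocks are independent and there are at most $2^B$ transcripts. Hence $\sum_{i,t}\mathcal I(\mathsf M;Z_{it})\le B$. Combining this with (B.1) and averaging over $t=J$ gives

$$\mathbb E_{J,\omega}\,h^2(\Pi_\emptyset,\Pi_{[m]})\le\frac{4\Lambda B}T+8\sum_i\delta_i .$$

A list drawn under $\Pi_\emptyset$ contains an independent uniform $J$ with probability at most $k/T$. The lemma follows from the total variation bound and Jensen's inequality. □

PROOF OF LEMMA 5.3. Let $\mathcal K$ be the set of laws $R'$ satisfying $\sum_z\{P(z)-\Lambda R'(z)\}_+\le\delta$. It is convex and compact, and it contains $P$.

Suppose the conclusion fails. By the minimax theorem, there is a convex combination $F$ of circuits of size $\tau$ and their complements such that $\mathbb E_{R'}F>\mathbb E_RF+\eta$ for all $R'\in\mathcal K$. By Hoeffding's inequality and a union bound over $\{0,1\}^w$, an average of $O(w/\eta^2)$ of these circuits approximates $F$ within $\eta/2$ everywhere. Replace $F$ by this average. Then

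$$(\mathrm B.2)\qquad\mathbb E_{R'}F>\mathbb E_RF\quad\text{for all }R'\in\mathcal K,$$

and each set $\{F>u\}$ is decided by a circuit of size $C\tau w/\eta^2$.

Remove mass $\delta$ from $P$, starting at the points where $F$ is largest, and call the remaining measure $P'$. Form $R'$ from $P'/\Lambda$ by putting the missing mass on a minimizer of $F$. Then $R'\in\mathcal K$, since $P-\Lambda R'\le P-P'$. For every $u\ge\min F$, the hiding hypothesis gives

$$R'(F>u)=\Lambda^{-1}\{P(F>u)-\delta\}_+\le R(F>u).$$

Integrating over $u$ contradicts (B.2). □

## APPENDIX C: TECHNICAL LEMMAS FOR THE LATTICE DESIGN

Throughout this appendix $d$ is large and $\varepsilon=e^{-s}$. The law $\nu$ is supported on the lattice $\mathsf L=\gamma(A\mathbb Z^\ell/q+\mathbb Z^n)$. This lattice is a union of $M\le q^\ell$ cosets of $\gamma\mathbb Z^n$. Put $v=\gamma^n/M$.

**Lemma C.1.** For all $b\ge1/2$ and $x\in\mathbb R^n$,

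$$(\mathrm C.1)\qquad\gamma^n\sum_{z\in\mathbb Z^n}\phi_b(x+\gamma z)\in[e^{-\varepsilon},e^{\varepsilon}],\qquad v\sum_{z\in\mathsf L}\phi_b(x+z)\in[e^{-\varepsilon},e^{\varepsilon}].$$

For $1\le j\le s$ and $x\in\mathsf L$,

$$(\mathrm C.2)\qquad\tfrac12v\phi_j(x)\le\nu_j(x)\le2v\phi_j(x).$$

For $1\le j\le s$, $g\in\mathbb R^n\setminus\{0\}$ and $u>0$,

$$(\mathrm C.3)\qquad\nu_j\{\|x\|^2>4jn\}\le3e^{-n/2},\qquad\nu\{\langle g,x\rangle>u\}\le2e^{-u^2/(2\|g\|^2)}.$$

PROOF. By Poisson summation, the first sum in (C.1) equals

$$\prod_{i=1}^n\Big\{1+2\sum_{r\ge1}e^{-2\pi^2br^2s}\cos(2\pi rx_i/\gamma)\Big\}.$$

Each factor is within $3e^{-\pi^2s}$ of 1, and $n\le d\le e^{\sqrt s}$. This proves the first claim. Averaging over the cosets proves the second.

The coset of $\mathrm{lift}(Ac/q)$ is uniform, so $\nu(x)/\{v\phi_1(x)\}\in[e^{-\varepsilon},e^\varepsilon]$. We have

$$\phi_j(z)\phi_1(x-z)=\phi_{j+1}(x)\,\phi_{j/(j+1)}\big(z-\tfrac j{j+1}x\big).$$

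Induction with (C.1) now gives $\nu_j(x)/\{v\phi_j(x)\}\in[e^{-2j\varepsilon},e^{2j\varepsilon}]$, which implies (C.2).

Finally, $\phi_j(x)e^{\|x\|^2/(4j)}=2^{n/2}\phi_{2j}(x)$ and $\phi_1(x)e^{\langle g,x\rangle}=e^{\|g\|^2/2}\phi_1(x-g)$. Hence $\mathbb E_{\nu_j}e^{\|x\|^2/(4j)}\le3\cdot2^{n/2}$ and $\mathbb E_\nu e^{\langle g,x\rangle}\le2e^{\|g\|^2/2}$. Markov's inequality, with $g$ rescaled in the second case, gives (C.3). □

PROOF OF LEMMA 5.4. The lift of a uniform vector has density $\phi_1$ divided by the first sum in (C.1) with $b=1$. It is therefore within $2\varepsilon$ of $N(0,I_n)$ in total variation. Since $md\varepsilon\to0$, the first claim follows.

For the second claim, fix $u$ and $e$. The variables $\mathrm{lift}(u+e)$ and $\mathrm{lift}(u)+\gamma e$ take values in the same coset. We have

$$\sqrt{\phi_1(x+\gamma e)\phi_1(x)}=e^{-\gamma^2\|e\|^2/8}\phi_1(x+\gamma e/2).$$

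By (C.1), their Hellinger affinity is at least $\exp(-\gamma^2\|e\|^2/8-2\varepsilon)$. Their total variation distance is thus at most $\|e\|+2\sqrt\varepsilon$. Replacing the designs in (L) by $X_i'+\gamma E_i$ costs at most $md(\rho\sqrt n+2\sqrt\varepsilon)\to0$.

The responses are now $y_i'+\gamma E_i\beta^*+\sigma\xi_i$. Conditionally on the designs, deleting the middle term shifts a Gaussian of variance $\sigma^2$. The total cost is at most $m\,\mathbb E\|E_i\beta^*\|/\sigma\le m\rho\sqrt{ns}/\sigma\le1/d$. □

PROOF OF LEMMA 5.5. Call a column $x$ of $Z$ *moderate* if $\langle y,x\rangle\le\frac12s\log D$. Let $\mathcal G$ be the event that $\|y\|^2\le4sn$ and all columns are moderate.

*Step 1: $\mathcal G$ is likely.* Fix $\omega$ and a column $x$. Let $y_-=y-x$ if $\omega$ selects $x$, and $y_-=y$ otherwise. Then $y_-$ is independent of $x$ and has law $\nu_{s-1}$ or $\nu_s$. By (C.3), we have

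$$\|x\|^2\le4n,\qquad\|y_-\|^2\le4sn,\qquad\langle y_-,x\rangle\le3n\log n,$$

except with probability $6e^{-n/2}+2\exp\{-(n/s)\log^2n\}$. These inequalities imply $\langle y,x\rangle\le4n\log n\le\frac12s\log D$. A union bound over the columns, with (5.2), gives

$$\mathbb P(\mathcal G^c)\le9de^{-n/2}+2\exp\{-(n/s)(\log n)(\log n-9)\}=o(n^{-a}).$$

*Step 2: one candidate solution.* Suppose that $\|y\|^2\le4sn$, and let $g$ be a sum of $j\le s$ moderate columns. Let $\nu_0$ be the point mass at zero. We claim that

$$(\mathrm C.4)\qquad\frac{\nu_{s-j}(y-g)}{\nu_s(y)}\le4D^{5j/8}.$$

For $j<s$, (C.2) bounds the ratio by

$$4\Big(\frac s{s-j}\Big)^{n/2}\exp\Big\{\frac{\|y\|^2-\|y-g\|^2}{2s}\Big\}\le4\Big(\frac s{s-j}\Big)^{n/2}e^{\langle y,g\rangle/s}.$$

The last exponential is at most $D^{j/2}$. By convexity in $j$, we have $\log\{s/(s-j)\}\le(2j/s)\log s$. The remaining factor is therefore at most $s^{nj/s}\le D^{j/8}$.

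For $j=s$, (C.2) and (5.2) bound the ratio by

$$\frac1{\nu_s(y)}\le2q^\ell\gamma^{-n}(2\pi s)^{n/2}e^{2n}\le2q^\ell(19s)^n\le2D^{s/4}n^{2n}\le2D^{s/2}.$$

This proves (C.4).

*Step 3: moments.* Put $\omega^0=\omega$, and let $\omega^1,\dots,\omega^n$ be independent and uniform. Let $\mathcal G_r$ be the event that $\|y\|^2\le4sn$ and all columns selected by $\omega^0,\dots,\omega^{r-1}$ are moderate. Since $\mathcal G\subseteq\mathcal G_r$,

$$(\mathrm C.5)\qquad\mathbb E\big[1_{\mathcal G}L^n\big]\le\mathbb E\prod_{r=1}^n\frac{1_{\mathcal G_r}\,1\{Z\beta_{\omega^r}=y\}}{\nu_s(y)} .$$

Condition on $\omega^0,\dots,\omega^{r-1}$ and the columns that they select. This determines $y$, the event $\mathcal G_r$ and the first $r-1$ factors. All other columns remain independent with law $\nu$.

If $\omega^r$ selects $j$ of the exposed columns, then (C.4) bounds the conditional expectation of the $r$th factor by $4D^{5j/8}$. In each group, $\omega^r$ selects an exposed column with probability at most $n/D$, independently across groups. Since $D\ge n^{16}$, the conditional expectation of the $r$th factor is at most

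$$4\big(1+nD^{-3/8}\big)^s\le4\exp(sn^{-5})\le8 .$$

Integrating out the factors in the order $r=n,\dots,1$ bounds (C.5) by $8^n$. Markov's inequality now gives

$$\mathbb P(L>22)\le\mathbb P(\mathcal G^c)+(8/22)^n=o(n^{-a}).\qquad\square$$
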